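\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{stp}[thm]{Setup}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dimv}{\operatorname{\underline{dim}}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Low}{\operatorname{Low}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Orderability of Artin groups}
\author{Claude}
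\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that every Artin group is left-orderable, and that every pure Artin group of finite rank is residually torsion-free nilpotent. We evaluate real central charges on nilpotent modules over a preprojective algebra, and compare the convex functions which arise at different braids. This shows that a polynomial action on a Kac--Moody unipotent group, together with linking numbers, detects every pure braid. The orderings come from expanding this action at the identity. In particular, group rings of Artin groups satisfy Kaplansky's zero divisor and unit conjectures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(W,S)$ be a Coxeter system, let $A$ be its Artin group, and let $P=\ker(A\to W)$ be the pure Artin group. Recall that a group is
\begin{enumerate}
\item \emph{left-orderable} if it has a total order invariant under left multiplication,
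\item \emph{bi-orderable} if it has a total order invariant under multiplication on both sides.
\end{enumerate}
Dehornoy \cite{Deh} proved that braid groups are left-orderable. Falk and Randell \cite{FR} proved that pure braid groups are residually torsion-free nilpotent, which makes them bi-orderable. It is a long-standing problem to extend these two theorems to all Artin groups; see \cite{DDRW,MR}.

Left-orderability is known for Artin groups that embed in mapping class groups of surfaces with boundary \cite{RW}, for right-angled Artin groups \cite{DT}, and for some poly-free families \cite{BMP}. Mulholland and Rolfsen \cite{MR} reduced the spherical case to type $E_8$, and we know of no earlier solution even there. On the pure side, Marin \cite{Mar} proved residual torsion-free nilpotence whenever $W$ is finite. His proof needs a faithful linear representation of $A$, which is not available in general.

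In this paper we treat all Coxeter systems. A related construction appears in the work of Lewis \cite{Lew} on real variations of stability. There, a \emph{real flow} declares which of two neighbouring alcoves is above the other, subject only to a condition around each wall of codimension two. A real flow lifts alcoves to braids, and so to hearts of nilpotent modules, which pair positively with a real central charge. The positive lift of $W$ to $A$ resembles one such flow, and we use all of its translates at once, in order to navigate the Artin group itself.

\subsection{Main results}

Our main result settles the first problem.

\begin{thm}[\ref{thm:left}]
Every Artin group is left-orderable.
\end{thm}

It is deduced from the solution of the second.

\begin{thm}[\ref{thm:pure}]
If $S$ is finite, then the pure Artin group $P$ is residually torsion-free nilpotent. In particular, it is bi-orderable.
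\end{thm}

The standard consequences of orderability then become available.

\begin{cor}[\ref{cor:rings}]
Let $k$ be a field. The group ring $k[A]$ has no zero divisors, and its only units are the scalar multiples of elements of $A$. If $S$ is finite, then $A$ has a locally indicable subgroup of finite index.
\end{cor}

In place of a linear representation we use a polynomial action of $A$ on a Kac--Moody unipotent group $N$, which generalises the braid action on Stokes matrices \cite{Dub,Boa}. The group $P$ fixes the identity of $N$ and acts by signs on the tangent space there. As in \cite{Mar}, the whole difficulty is then to show that the action loses no information.

By work of Kashiwara, Kim, Oh and Park \cite{KKOP1,KKOP2}, the leading terms of this action are governed by an action on finite sequences of general nilpotent modules over a preprojective algebra. Their theorem, recalled as Theorem~\ref{thm:kkop}, is our main external input. The terms of such a sequence are indexed by $\Z$ and called \emph{layers}. We prove the following.

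\begin{thm}[\ref{thm:positive}]
Place the vertex simples in layer $0$. A braid $b\in A$ is positive if and only if $b^{-1}$ moves none of them into a positive layer.
\end{thm}

To prove this, we translate the positive lift by a braid $b$, call the result the \emph{flow} based at $b$, and evaluate real central charges on the top layer. The values over all alcoves assemble into one convex function. The flows based at neighbouring braids agree on one side of a wall, and on the other side their functions satisfy an inequality. These facts allow us to remove the peaks from any path in $A$.

Several ideas here come from elsewhere. Measuring a spherical coset by a harmonic extension is suggested by the harmonic heights in OpenAI's proof of the $K(\pi,1)$ conjecture \cite{OAI}, although we use no result of that paper. Reading divisors of a positive braid from an extremal layer goes back to Brav--Thomas \cite{BT} and Jensen \cite{Jen}. The convex functions are support functions of the polytopes of Baumann--Kamnitzer--Tingley \cite{BKT}. In finite type, faithfulness of the action of \cite{KKOP2} is due to the same authors \cite{KKOP3}.

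\subsection{Structure of the paper}

In \S\ref{sec:back} we collect what we need on Coxeter systems, nilpotent modules and bosonic extensions. In \S\ref{sec:real} we introduce the real charge of the top layer and the height of a residue, and use them to recognise positive braids. The orderings are constructed in \S\ref{sec:order}.

\subsection{Notation and conventions}

The set $S$ is finite unless stated otherwise, and its elements denote generators of both $W$ and $A$. The submonoid of $A$ generated by $S$ is $A^+$, and $\bw\in A^+$ is the lift of a reduced expression of $w\in W$. For $J\subseteq S$ we write $W_J$, $A_J$ and $A_J^+$ for the subgroups and the submonoid generated by $J$. We call $J$ \emph{spherical} if $W_J$ is finite. Modules are finite-dimensional over $\C$.

\section{Background}\label{sec:back}

\subsection{Coxeter framework}\label{ssec:cox}

Let $(m_{st})$ be the Coxeter matrix. Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$ and symmetric form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. The group $W$ acts faithfully on $V$ by $sv=v-(v,\alpha_s)\alpha_s$, and contragrediently on $V^*$. Write $(\omega_s)$ for the dual basis, $v_s=\omega_s(v)$ for coordinates, and $\rho=\sum_s\omega_s$. An element $Y\in V^*$ is called a \emph{real charge}. It is \emph{dominant} if $Y(\alpha_s)\geq0$ for all $s$.

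Let $V_J$ be the span of the $\alpha_s$ with $s\in J$. The set $J$ is spherical exactly when the form is positive definite on $V_J$. In that case $V=V_J\oplus V_J^\perp$, and the inverse of the Gram matrix of $J$ has non-negative entries and positive diagonal.

\begin{lem}\label{lem:vinberg}
Let $d\in V$ have non-negative coordinates, and let $J$ be spherical with $d\in V_J^\perp$. Put $J^+=\{s\in S\mid (d,\alpha_s)>0\}$. Then $J\cup J^+$ is spherical.
\end{lem}
\begin{proof}
Let $K$ be a connected component of $J\cup J^+$ which meets $J^+$; the other components lie in $J$. Put $d'=\sum_{s\in K}d_s\alpha_s$. Then $(d',\alpha_s)\geq(d,\alpha_s)\geq0$ for $s\in K$, and the second inequality is strict for some $s$. By Perron--Frobenius, the least eigenvalue $\lambda$ of the Gram matrix of $K$ has an eigenvector $v$ with positive entries. Hence $\lambda\sum_{s\in K} v_sd_s=\sum_{s\in K} v_s(d',\alpha_s)>0$, and so $\lambda>0$.
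\end{proof}

We pass to a simple graph by unfolding, as in \cite{CP}, and keep track of Perron--Frobenius weights, as in \cite{HL}. For each pair $e=\{s,t\}$ with $m_{st}\geq3$, let $L_e$ be the path with $m_{st}-1$ vertices if $m_{st}<\infty$, and a triangle otherwise. Its adjacency matrix has a positive eigenvector $p_e$ with eigenvalue $2\cos(\pi/m_{st})$. Let $\Lambda$ be the product of the vertex sets of the $L_e$, and put $p(\lambda)=\prod_e p_e(\lambda_e)$ for $\lambda\in\Lambda$.

\begin{dfn}
The graph $\Gamma$ has vertex set $I=S\times\Lambda$. The vertices $(s,\lambda)$ and $(t,\mu)$ are joined when $s\neq t$, $m_{st}\geq3$, the coordinates of $\lambda$ and $\mu$ at $e=\{s,t\}$ are adjacent in $L_e$, and their other coordinates agree. We put $I_s=\{s\}\times\Lambda$.
\end{dfn}

There are no edges inside $I_s$. If $3\leq m_{st}<\infty$, then $I_s\cup I_t$ spans a disjoint union of paths of type $A_{m_{st}-1}$, whose Coxeter number is $m_{st}$. Hence sending $s$ to the product of the generators indexed by $I_s$ defines a homomorphism from $A$ to the Artin group $A_\Gamma$, and one from $W$ to the Weyl group $W_\Gamma$. We do not assume that these are injective. All actions of $A_\Gamma$ are regarded as actions of $A$.

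Let $Q=\Z^I$ be the root lattice of $\Gamma$, with simple roots $\alpha_i$ and simple reflections $s_i$. The eigenvector equation says that the surjection
\begin{equation}\label{eqn:pi}
\varpi\colon \R^I\to V,\qquad \alpha_{(s,\lambda)}\mapsto p(\lambda)\alpha_s
\end{equation}
is $W$-equivariant.

\subsection{Homological framework}\label{ssec:hom}

Let $\Pi$ be the preprojective algebra of $\Gamma$, with vertex simples $S_i$. A $\Pi$-module is \emph{nilpotent} if all of its composition factors are vertex simples. For such a module $H$ and $Y\in(\R^I)^*$, put
\[
F_H(Y)=\max\{Y(\dimv K)\mid K\subseteq H\text{ a submodule}\}.
\]

Fix $i\in I$ and let $\widetilde H$ be the sum of the spaces $H_j$ over the neighbours $j$ of $i$. The arrows at $i$, with suitable signs, give maps $\out\colon H_i\to\widetilde H$ and $\inn\colon\widetilde H\to H_i$ with $\inn\circ\out=0$. The $S_i$-socle of $H$ is $\ker(\out)$. The \emph{reflection} $\Sigma_iH$ is obtained by replacing $H_i$ with $\ker(\inn)$; the new outgoing map is the inclusion, and the new incoming map is $\out\circ\inn$. Thus $S_i$ is not a submodule of $\Sigma_iH$. If $j\neq i$ is not a neighbour of $i$, then $\Sigma_i$ does not change the $S_j$-socle.

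\begin{lem}\label{lem:reflect}
Suppose that $Y(\alpha_i)\leq0$.
\begin{enumerate}
\item We have $F_{\Sigma_iH}(s_iY)=F_H(Y)$.
\item If $S_i$ is not a submodule of $H$, then $F_H(s_iY)\leq F_H(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take subspaces $K_j\subseteq H_j$ for $j\neq i$, stable under the arrows which avoid $i$, and let $\widetilde K\subseteq\widetilde H$ be the corresponding sum. They extend to a submodule of $H$ by any $K_i$ with $\inn(\widetilde K)\subseteq K_i\subseteq\out^{-1}(\widetilde K)$. Such a $K_i$ exists exactly when $\out\circ\inn$ preserves $\widetilde K$, and the condition is the same for $\Sigma_iH$.

Assume that it holds. Let $K^-$ and $K^+$ be the smallest and largest extensions in $H$, and let $K'$ be the largest in $\Sigma_iH$. Then $K^-_i=\inn(\widetilde K)$ and $K'_i=\widetilde K\cap\ker(\inn)$, so $\dimv K'=s_i\dimv K^-$. Since $Y(\alpha_i)\leq0\leq(s_iY)(\alpha_i)$, the charge $Y$ is maximised on smallest extensions and $s_iY$ on largest ones. This proves (1).

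In (2) the map $\out$ embeds $K_i^+$ in $K_i'$. Therefore
\[
(s_iY)(\dimv K^+)\leq(s_iY)(\dimv K')=Y(\dimv K^-)\leq F_H(Y).\qedhere
\]
\end{proof}

Let $B$ be the set of irreducible components of the varieties of nilpotent $\Pi$-modules, and write $0\in B$ for the zero module. By \cite{KS}, this is the crystal $B(\infty)$. On a dense open subset of $c\in B$, the set of dimension vectors of submodules is constant, and we call the modules in this subset \emph{general}. For general $H$ put
\[
\varepsilon_i(c)=\dim\Hom(S_i,H),\qquad \varepsilon_i^*(c)=\dim\Hom(H,S_i).
\]
The crystal operator $\tilde f_i$ adds a copy of $S_i$ to the socle, and raises $\varepsilon_i$ by one.

Let $\Sigma_ic$ be the component obtained from $c$ by removing the $S_i$-top and then applying the Saito reflection. By \cite[\S5]{BKT}, for $H$ in a dense open subset of $c$ the module $\Sigma_iH$ is general in $\Sigma_ic$. In particular $\varepsilon_i(\Sigma_ic)=0$, and $\Sigma_ic=0$ exactly when $c$ is the component of some $S_i^{\oplus k}$.

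\subsection{Bosonic extensions}\label{ssec:boson}

Let $\fn$ be the positive part of the Kac--Moody algebra of $\Gamma$, and let $N$ be its pro-unipotent group. The coordinate ring $\C[N]$ is a polynomial ring graded by $Q$, and the \emph{degree} of a homogeneous element is the height of its weight. The group $X=\Hom(Q,\{\pm1\})$ acts on $\fn$, $N$ and $\C[N]$ through the grading.

The quantum coordinate ring $A_q(\fn)$ has its dual canonical basis $(\varphi_c)_{c\in B}$, and we write $f_i$ for the element indexed by $S_i$. From now on we suppress normalising powers of $q^{1/2}$. The $\varphi_c$ with $\varepsilon_i(c)=0$ span a subalgebra $\mathcal A_i$, and those with $\varepsilon_i^*(c)=0$ span a subalgebra $\mathcal A_i^*$. Over each of these, $A_q(\fn)$ is free on the powers of $f_i$, and this remains true over $\Z[q^{\pm1/2}]$. Lusztig's symmetry is an isomorphism $\mathcal A_i\to\mathcal A_i^*$; see \cite[Chapter 38]{Lus} and \cite{Kim}.

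The \emph{bosonic extension} is the algebra generated by copies of $A_q(\fn)$ indexed by $m\in\Z$, called \emph{layers}, subject to
\[
f_{i,m}f_{j,l}=q^{(-1)^{l-m+1}(\alpha_i,\alpha_j)}f_{j,l}f_{i,m}+\delta_{ij}\delta_{l,m+1}(1-q^2)\qquad(m<l).
\]
Let $\widehat B$ be the set of sequences $\bc=(c_m)_{m\in\Z}$ in $B$ with almost all terms $0$. Write $|\bc|$ for the sum of the total dimensions of the $c_m$. The ordered products $M(\bc)=\cdots\varphi_{c_1}\varphi_{c_0}\varphi_{c_{-1}}\cdots$, with $\varphi_{c_m}$ taken in layer $m$, form a basis of the bosonic extension.

\begin{thm}[\cite{KKOP1,KKOP2}]\label{thm:kkop}
The following statements hold.
\begin{enumerate}
\item The group $A_\Gamma$ acts on the bosonic extension by algebra automorphisms $\T_i$. We have $\T_if_{i,m}=f_{i,m+1}$, and $\T_i$ restricts to Lusztig's symmetry $\mathcal A_i\to\mathcal A_i^*$ in every layer.
\item There is a \emph{global basis} $(G(\bc))_{\bc\in\widehat B}$, containing the $f_{i,m}$, such that
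\[
G(\bc)\in M(\bc)+\sum_{|\bc'|<|\bc|}q\Z[q]\,M(\bc').
\]
\item Each $\T_i$ permutes the global basis. The induced action on $\widehat B$ is given by
\begin{equation}\label{eqn:crystal}
(\T_i^{-1}\bc)_m=\tilde f_i^{\,\varepsilon_i^*(c_{m+1})}\,\Sigma_ic_m .
\end{equation}
\end{enumerate}
\end{thm}

Duality of modules exchanges $\varepsilon_i$ and $\varepsilon_i^*$, and we have labelled the basis so that (1) reads as stated. Formula \eqref{eqn:crystal}, introduced by Park \cite{Par} in finite type, is the reduction of (1) modulo $q$. It moves the $S_i$-top of each layer into the socle of the layer below, and reflects what remains.

Setting $q^{1/2}=1$ in the integral span of the $M(\bc)$ and extending scalars gives
\[
\cO=\bigotimes_{m\in\Z}\C[N],
\]
the ring of polynomial functions of sequences $(u_m)$ in $N$. By Theorem~\ref{thm:kkop}, the $G(\bc)$ specialise to a basis of $\cO$ and the $\T_i$ act on $\cO$.

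Let $x_i\colon\C\to N$ be the root subgroup of $\alpha_i$. Let $N_i\subset N$ be the normal subgroup corresponding to the other positive roots, so that $N=N_i\rtimes x_i(\C)$. At $q=1$, the algebras $\mathcal A_i$ and $\mathcal A_i^*$ consist of the functions invariant under translation by $x_i(\C)$ on one side or the other. Replacing $N$ by its opposite if necessary, we take $\mathcal A_i$ to be left-invariant.

\begin{lem}\label{lem:classical}
On $\cO$, the map $\T_i$ is pullback along
\begin{equation}\label{eqn:points}
\bigl(u'_m\,x_i(a_m)\bigr)_{m}\longmapsto\bigl(x_i(a_{m+1})\,\sigma_i(u'_m)\bigr)_{m}\qquad(u'_m\in N_i).
\end{equation}
Here $\sigma_i$ is an automorphism of $N_i$ which permutes root spaces according to $s_i$. Its square is the restriction of an element $\chi_i\in X$ with $\chi_i(\alpha_i)=1$.
\end{lem}
\begin{proof}
Restriction identifies the specialisations of both $\mathcal A_i$ and $\mathcal A_i^*$ with $\C[N_i]$. Lusztig's symmetry is an isometry for his bilinear form \cite[38.2.1]{Lus}. On the enveloping algebra of $N_i$, it specialises to the action of the standard lift of $s_i$. Dually, it specialises on $\C[N_i]$ to pullback along conjugation $\sigma_i$ by a lift of $s_i$, where the normalisation may introduce a factor $\chi\in X$. Then $\chi_i(\gamma)=(-1)^{(\alpha_i,\gamma)}\chi(\gamma)\chi(s_i\gamma)$, and so $\chi_i(\alpha_i)=1$.

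Now take $\psi_m$ in the copy of $\mathcal A_i$ in layer $m$. By Theorem~\ref{thm:kkop}(1), $\T_i$ sends the ordered product of the $f_{i,m}^{k_m}\psi_m$ to the ordered product of the $(\T_i\psi_m)f_{i,m}^{k_{m-1}}$. Such products span, and at $q=1$ this is \eqref{eqn:points}.
\end{proof}

\section{Real charges and heights}\label{sec:real}

In this section we regard elements of $A$ as lifts of alcoves, and $bs$ as lying \emph{below} $b$. The flow based at $b$, which resembles a real flow of \cite{Lew}, assigns the braid $b\bw$ to the alcove indexed by $w$. We compare these flows as $b$ varies.

\subsection{The charge of the top layer}\label{ssec:charge}

For $j\in I$, let $\bc^j\in\widehat B$ have $S_j$ in layer $0$ and be zero elsewhere. For $n\in\Z$ put
\[
R_n=\{b\in A\mid (\T_b^{-1}\bc^j)_m=0\text{ for all }j\in I\text{ and all }m>n\}.
\]
These sets increase with $n$, their union is $A$, and $1\in R_0$. We view them as full subgraphs of the Cayley graph, whose edges join $b$ to $bs$.

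\begin{stp}\label{stp:top}
Fix $n$. For $b\in R_n$, let $H_b$ be the direct sum over $j\in I$ of a general module in $(\T_b^{-1}\bc^j)_n$. Using the map \eqref{eqn:pi}, define
\[
d_b=\varpi(\dimv H_b),\qquad \Omega_b=\{\varpi(\dimv K)\mid K\subseteq H_b\},\qquad F_b(Y)=\max_{\mu\in\Omega_b}Y(\mu)
\]
for $Y\in V^*$. The dimension vectors of submodules of a direct sum are the sums of those for the summands, so these do not depend on any choices. Note that $d_b=0$ if and only if $b\in R_{n-1}$, and that $F_b(Y)=Y(d_b)$ for dominant $Y$.
\end{stp}

\begin{ppn}\label{ppn:rules}
Let $b\in R_n$ and $s,t\in S$.
\begin{enumerate}
\item We have $bs\in R_n$, and $F_{bs}(sY)=F_b(Y)$ whenever $Y(\alpha_s)\leq0$.
\item We have $bs^{-1}\in R_n$ if and only if no $S_i$ with $i\in I_s$ is a submodule of $H_b$. In that case $F_b(sY)\leq F_b(Y)$ whenever $Y(\alpha_s)\leq0$.
\item If $bs^{-1},bt^{-1}\in R_n$, then $b\bw^{-1}\in R_n$ for all $w\in W_{\{s,t\}}$.
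\end{enumerate}
\end{ppn}
\begin{proof}
Suppose that $\bc$ vanishes above layer $n$. By \eqref{eqn:crystal} so does $\T_i^{-1}\bc$, and its layer $n$ is $\Sigma_ic_n$. Applying \eqref{eqn:crystal} to $\T_i\bc$ shows that $\T_i\bc$ vanishes above layer $n+1$, and that its layer $n+1$ is $S_i^{\oplus\varepsilon_i(c_n)}$. Since $I_s$ contains no edges, we may apply these facts and Lemma~\ref{lem:reflect} to its vertices one at a time, with the charge $Y\circ\varpi$. This proves (1) and (2).

For (3), assume $s\neq t$ and write $w^{-1}=s_1\cdots s_k$ as a reduced word. Put
\[
Y=-w^{-1}(\omega_s+\omega_t)-M\sum_{r\neq s,t}\omega_r .
\]
By (2), the socle of $H_b$ is supported away from $I_s\cup I_t$. So every nonzero $\mu\in\Omega_b$ has a positive coordinate outside $\{s,t\}$, and $F_b(Y)=0$ for $M\gg0$. Now $w\alpha_{s_1}$ is a negative root, so $Y(\alpha_{s_1})>0$. Hence no $S_i$ with $i\in I_{s_1}$ is a submodule of $H_b$, and $bs_1^{-1}\in R_n$. By (1) we have $F_{bs_1^{-1}}(s_1Y)=F_b(Y)=0$. The charge $s_1Y$ has the same form as $Y$, with the word $s_2\cdots s_k$, so we may repeat the argument. We obtain $bs_1^{-1}\cdots s_k^{-1}\in R_n$.
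\end{proof}

Taking $Y=\omega_t$ with $t\neq s$ in (1) gives
\begin{equation}\label{eqn:onecoord}
d_{bs}-d_b\in\R\alpha_s .
\end{equation}
Iterating (1) along a reduced word gives
\begin{equation}\label{eqn:flow}
F_b(wY)=Y(d_{b\bw})\qquad(w\in W,\ Y\text{ dominant}).
\end{equation}
Thus the charges of the top layers along the flow based at $b$ are the values of the single convex function $F_b$.

\subsection{Residues and heights}\label{ssec:height}

A \emph{residue} of \emph{type} $J$ is a coset $U=bA_J$, where $J$ is spherical and $b\in R_n$. The type is part of the data, and an inclusion of residues is required to include the types. Let $\cC$ be the graph whose vertices are the residues and whose edges are the proper inclusions.

\begin{lem}\label{lem:directed}
Let $U$ be a residue of type $J$ and let $b,b'\in U\cap R_n$.
\begin{enumerate}
\item There are $p,p'\in A_J^+$ with $bp=b'p'$.
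\item There is $b^+\in U\cap R_n$ with $b,b'\in b^+A_J^+$.
\end{enumerate}
\end{lem}
\begin{proof}
Any two elements $p,p'$ of a spherical Artin monoid have a least common left multiple $p\vee p'$, and every element of the group has the form $p(p')^{-1}$ \cite{BS}. This gives (1). We work in the abstract monoid of type $J$, which maps onto $A_J^+$.

Put $b_0=bp$ and $E=\{g\mid b_0g^{-1}\in R_n\}$. This set contains $p$ and $p'$, and it is closed under right divisors by Proposition~\ref{ppn:rules}(1). We claim that $rg,r'g\in E$ implies $(r\vee r')g\in E$. Given this, $b^+=b_0(p\vee p')^{-1}$ satisfies (2).

We induct on the length of $r\vee r'$. We may assume that $r$ ends in $s$ and $r'$ ends in $t$. If $s=t$, then we apply the inductive hypothesis with $sg$ in place of $g$. Otherwise $\Delta=s\vee t$ is a right divisor of $r\vee r'$, and $\Delta g\in E$ by Proposition~\ref{ppn:rules}(3). The inductive hypothesis at $sg$ and at $tg$ shows that $(r\vee\Delta)g$ and $(r'\vee\Delta)g$ lie in $E$. Applying it once more at $\Delta g$ proves the claim.
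\end{proof}

By part (1) and \eqref{eqn:onecoord}, the coordinates of $d_b$ outside $J$ are the same for all $b\in U\cap R_n$. The following is therefore well defined.

\begin{dfn}
For a residue $U$ of type $J$, let $d(U)$ be the orthogonal projection of $d_b$ to $V_J^\perp$, where $b\in U\cap R_n$. The \emph{height} of $U$ is $h(U)=\rho(d(U))$. For $\eta>0$, let $\cC_{<\eta}$ be the full subgraph of $\cC$ on the residues of height less than $\eta$.
\end{dfn}

The vector $d(U)$ agrees with $d_b$ outside $J$. Its coordinates are non-negative, because the inverse Gram matrix of $J$ is non-negative. The coordinates of $d_b$ are sums of the finitely many positive numbers $p(\lambda)$. Hence only finitely many heights lie below any given bound.

For $b\in U\cap R_n$ put $e_b=d_b-d(U)\in V_J$. If $U_1\subseteq U$ has type $J_1$ and $b\in U_1\cap R_n$, then
\begin{equation}\label{eqn:down}
h(U_1)-h(U)=\sum_{t\in J\setminus J_1}\kappa_t\,(e_b)_t\qquad\text{with all }\kappa_t>0 .
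\end{equation}
Indeed, $d(U_1)-d(U)$ is the projection of $e_b$ to $V_{J_1}^\perp$. For $t\notin J_1$, the projection of $\alpha_t$ is $\alpha_t$ plus a non-negative combination of simple roots.

If instead $U\subseteq U_2$ and $U_2$ has type $J_2$, then $d(U)-d(U_2)$ is the projection of $d(U)$ to $V_{J_2}$. Therefore
\begin{equation}\label{eqn:up}
h(U)-h(U_2)=\sum_{t\in J_2}\kappa'_t\,(d(U),\alpha_t)\qquad\text{with all }\kappa'_t>0 ,
\end{equation}
where the $\kappa'_t$ are the row sums of the inverse Gram matrix of $J_2$.

\subsection{Descending inside a residue}\label{ssec:descend}

Fix a residue $U$ of type $J$, with height $\eta$. Say that $b\in U\cap R_n$ is \emph{negative at} $t\in J$ if $(e_b)_t<0$, and call $U$ \emph{steep} if some element is negative at some $t$. By \eqref{eqn:down}, $U$ is steep exactly when it contains a residue of smaller height.

For $b\in U\cap R_n$ and $y\in V_J^*$ define
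\[
\Omega_b^U=\{\mu-d(U)\mid\mu\in\Omega_b\}\cap V_J,\qquad g_b(y)=\max_{\nu\in\Omega^U_b}y(\nu).
\]
This function is convex and positively homogeneous. Extend $y$ by zero on $V_J^\perp$, and put $Y_0=\sum_{r\notin J}\omega_r$, which is fixed by $W_J$. For $M\gg0$ we have $F_b(y+MY_0)=g_b(y)+MY_0(d(U))$. So Proposition~\ref{ppn:rules} gives, for $s\in J$ and $y(\alpha_s)\leq0$,
\begin{align}
g_{bs}(sy)&=g_b(y),\label{eqn:g1}\\
g_b(sy)&\leq g_b(y)\qquad\text{if }bs^{-1}\in R_n.\label{eqn:g2}
\end{align}

Let $C\subset V_J^*$ be the closed dominant chamber. Write a nonzero $y$ as $wy^+$ with $w\in W_J$ and $y^+\in C$, and put $J_y=\{t\in J\mid y^+(\alpha_t)=0\}$. As in \eqref{eqn:flow},
\begin{equation}\label{eqn:g3}
g_b(y)=y^+(e_{b\bw}).
\end{equation}
The residue $U(b,y)=b\bw A_{J_y}\subsetneq U$ does not depend on the choice of $w$. If $y'$ is close to $y$, then every chamber containing $y'$ contains $y$, and $U(b,y')\subseteq U(b,y)$.

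Finally, suppose that $b=b's$ with $b'\in R_n$ and $s\in J$, and that $y(\alpha_s)\geq0$. We may choose $w$ above with $\ell(sw)>\ell(w)$, and then $b\bw=b'(s\bw)$. Hence
\begin{equation}\label{eqn:share}
U(b,y)=U(b',sy)\qquad\text{and}\qquad g_b(y)=g_{b'}(sy).
\end{equation}
In other words, the flows based at $b$ and $b'$ agree on one side of the wall of $s$.

\begin{ppn}\label{ppn:local}
The residues contained in $U$ which have height less than $\eta$ all lie in one component of $\cC_{<\eta}$. If $U$ is steep, then every $b\in U\cap R_n$ lies in $b^+A_J^+$ for some $b^+\in U\cap R_n$ such that $g_{b^+}$ takes a negative value.
\end{ppn}
\begin{proof}
Let $b$ be negative at exactly the elements of $K\neq\varnothing$. By \eqref{eqn:down}, the residues $bA_{J\setminus K'}$ with $\varnothing\neq K'\subseteq K$ have height less than $\eta$. They all contain $bA_{J\setminus K}$, so they lie in one component $[b]$ of $\cC_{<\eta}$. If $t\in K$, then every $b_1\in bA_{J\setminus\{t\}}\cap R_n$ is also negative at $t$, and $[b_1]=[b]$. By \eqref{eqn:down} again, each residue in $U$ of height less than $\eta$ lies in some component $[b]$. So we must show that $[b]$ is independent of $b$.

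Let $b\in U\cap R_n$ be arbitrary, and suppose that $g_b(y)<0$. By \eqref{eqn:g3}, the elements of $U(b,y)\cap R_n$ are all negative at some common $t\notin J_y$. They therefore determine one component $[b,y]$. This is locally constant in $y$, and the set $\{g_b<0\}$ is convex. Hence $[b,y]$ does not depend on $y$, and we denote it by $\langle b\rangle$. If $b$ is itself negative at $t$, then taking $y=\omega_t|_{V_J}$ shows that $\langle b\rangle=[b]$.

Suppose that $\langle b\rangle$ is defined and that $b=b's$ with $b'\in R_n$ and $s\in J$. By \eqref{eqn:g2} we may choose $y$ with $g_b(y)<0$ and $y(\alpha_s)\geq0$. Then \eqref{eqn:share} shows that $\langle b'\rangle$ is defined and equals $\langle b\rangle$. Iterating, $\langle b^+\rangle=\langle b\rangle$ whenever $b^+\in R_n$ and $b\in b^+A_J^+$. Both statements now follow from Lemma~\ref{lem:directed}(2).
\end{proof}

We also have to deal with residues of equal height. Call a residue $U_1\subseteq U$ of type $J_1$ \emph{level} if $d(U_1)=d(U)$. Equivalently, $e_b\in V_{J_1}$ for $b\in U_1\cap R_n$. In that case $e_b$ is the same whether it is computed in $U_1$ or in $U$.

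\begin{ppn}\label{ppn:level}
A level residue $U_1\subseteq U$ is steep if and only if $U$ is steep.
\end{ppn}
\begin{proof}
If $U_1$ is steep then so is $U$. Assume that $U$ is steep, and induct on $|J|$. Each proper subresidue has the form $U(b,y)$. So it suffices to prove that $U(b,y)$ is steep whenever it is level. We do this by a second induction, on the least length of $p\in A_J^+$ such that $bp^{-1}\in R_n$ and $g_{bp^{-1}}$ takes a negative value. Such a $p$ exists by Proposition~\ref{ppn:local}. Note that $g_b(y)=0$ by \eqref{eqn:g3}.

Suppose first that $g_b(y_1)<0$ for some $y_1$. For small $\epsilon>0$ we have $g_b(y+\epsilon y_1)<0$ and $U(b,y+\epsilon y_1)\subseteq U(b,y)$. So $U(b,y)$ contains a negative element, and being level, it is steep.

Now suppose that $g_b\geq0$. Then $b=b's$, where the second inductive hypothesis applies to $b'$. Consider the convex cone $L=\{g_b=0\}$, which contains $y$. By \eqref{eqn:g3}, all the vectors $e_{b\bw}$ have non-negative coordinates. It follows that $U(b,z)$ is level for every nonzero $z\in L$. We record two facts.
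\begin{enumerate}
\item[(a)] By the first inductive hypothesis, whether $U(b,z)$ is steep is locally constant in $z\in L\setminus\{0\}$.
\item[(b)] If $z\in L\setminus\{0\}$ and $z(\alpha_s)\geq0$, then $U(b,z)=U(b',sz)$ is steep, by \eqref{eqn:share} and the second inductive hypothesis.
\end{enumerate}
By (b) we may assume that $y(\alpha_s)<0$. Then $sy\in L$ by \eqref{eqn:g2}, and $U(b,sy)$ is steep by (b). If $L\setminus\{0\}$ is connected, then (a) finishes the proof.

Otherwise $L$ is a line. Then $sy=-y$, so $L$ is spanned by $(\alpha_s,-)$. As $g_b$ vanishes on $L$, every element of $\Omega_b^U$ is orthogonal to $\alpha_s$. Such an element comes from a submodule $K\subseteq H_b$. A composition series of $H_b/K$ joins it to $e_b$ inside $\Omega_b^U$, by steps which are nonzero multiples of simple roots. These steps are orthogonal to $\alpha_s$, so none is a multiple of $\alpha_s$. Hence $\omega_s$ is constant on $\Omega_b^U$. Since $g_b\geq0$, this constant is zero, and so $\omega_s|_{V_J}\in L$.

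Thus $\omega_s$ is proportional to $(\alpha_s,-)$ on $V_J$. This means that $s$ commutes with $J'=J\setminus\{s\}$, and that $U(b,sy)=bA_{J'}$ and $U(b,y)=bsA_{J'}$. Choose $b_1\in bA_{J'}\cap R_n$ which is negative at some $t\in J'$. Then $b_1s$ lies in $bsA_{J'}\cap R_n$, and it is negative at $t$ by \eqref{eqn:onecoord}. So $U(b,y)$ is steep.
\end{proof}

\subsection{Positive braids}\label{ssec:positive}

For a residue $U$, let $\Low(U)$ be the set of its neighbours in $\cC$ which have smaller height.

\begin{lem}\label{lem:low}
Let $U$ be a residue of height $\eta>0$.
\begin{enumerate}
\item The set $\Low(U)$ lies in one component of $\cC_{<\eta}$.
\item If $U\subset U'$ and $h(U')=\eta$, then $\Low(U)$ and $\Low(U')$ are either both empty or have a common element.
\end{enumerate}
\end{lem}
\begin{proof}
Write $U=bA_J$ and $J^+=\{t\mid(d(U),\alpha_t)>0\}$. For $\varnothing\neq K\subseteq J^+$, the set $J\cup K$ is spherical by Lemma~\ref{lem:vinberg}. By \eqref{eqn:up}, the residue $U^K=bA_{J\cup K}$ lies in $\Low(U)$.

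(1) By \eqref{eqn:up}, a member of $\Low(U)$ which contains $U$ also contains some $U^{\{t\}}$, and $U^{\{t\}}\subseteq U^{J^+}$. So the members containing $U$ lie in one component. So do the members contained in $U$, by Proposition~\ref{ppn:local}. Members of the two kinds are adjacent to each other.

(2) Let $J'$ be the type of $U'$. If $d(U)\neq d(U')$, then the terms of the sum \eqref{eqn:up} for $U\subset U'$ are not all zero, but their total is zero. So there is $t\in J'\cap J^+$, and $U^{\{t\}}$ is a common element.

Suppose that $d(U)=d(U')$. If $J^+\neq\varnothing$, then $bA_{J'\cup J^+}$ is a common element. If $J^+=\varnothing$, then both sets consist of subresidues, so $\Low(U)\subseteq\Low(U')$. By Proposition~\ref{ppn:level}, one is empty exactly when the other is.
\end{proof}

\begin{ppn}\label{ppn:connected}
Two elements of $R_{n-1}$ which are joined by a path in $R_n$ are joined by a path in $R_{n-1}$.
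\end{ppn}
\begin{proof}
Replace each edge between $b$ and $bs$ by the residues $\{b\}\subset bA_{\{s\}}\supset\{bs\}$. This gives a path in $\cC$ whose endpoints have height zero. Suppose that its greatest height $\eta$ is positive, and take a maximal run $U_1,\dots,U_k$ of consecutive vertices of height $\eta$. The vertex before the run lies in $\Low(U_1)$, and the vertex after it lies in $\Low(U_k)$. By Lemma~\ref{lem:low}, the sets $\Low(U_i)$ are all nonempty and lie in one component of $\cC_{<\eta}$. We may therefore replace every such run by a path in $\cC_{<\eta}$. Only finitely many heights lie below $\eta$, so repeating this gives a path of residues of height zero.

Let $U=bA_J$ have height zero, with $b\in R_n$. Then $d(U)=0$, so $\Omega_b\subset V_J$. If $w$ is the longest element of $W_J$, then $(w\rho)(\alpha_t)<0$ for all $t\in J$. By \eqref{eqn:flow} we get $\rho(d_{b\bw})=F_b(w\rho)=0$, and so $b\bw\in R_{n-1}$. Thus $U\cap R_{n-1}$ is nonempty. It is connected, by Lemma~\ref{lem:directed}(1) and Proposition~\ref{ppn:rules}(1) applied to $n-1$. Along our path these sets are related by inclusions, and the result follows.
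\end{proof}

\begin{thm}\label{thm:positive}
We have $R_0=A^+$. In particular, if $b\in A$ fixes $\bc^j$ for all $j\in I$, then $b=1$.
\end{thm}
\begin{proof}
Proposition~\ref{ppn:rules}(1) gives $A^+\subseteq R_0$. Any path in the Cayley graph lies in some $R_n$, so $R_0$ is connected by Proposition~\ref{ppn:connected}. It is therefore enough to show that $b\in A^+$ and $bs^{-1}\in R_0$ imply $bs^{-1}\in A^+$. We induct on the length of $b$.

For $n=0$ the module $H_1$ is the sum of the vertex simples, so $s^{-1}\notin R_0$. Hence $b\neq1$, and $bt^{-1}\in A^+$ for some $t\in S$. We may assume that $t\neq s$. By Proposition~\ref{ppn:rules}(3), the elements
\[
bt^{-1},\quad bt^{-1}s^{-1},\quad bt^{-1}s^{-1}t^{-1},\quad\dots
\]
with at most $m_{st}$ inverted letters lie in $R_0$. By induction they lie in $A^+$, one after another. Their lengths decrease, so $m_{st}<\infty$. The last one is $b\Delta^{-1}$, where $\Delta$ lifts the longest element of $W_{\{s,t\}}$. Thus $bs^{-1}=(b\Delta^{-1})(\Delta s^{-1})\in A^+$.

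If $b$ fixes every $\bc^j$, then $b$ and $b^{-1}$ both lie in $R_0=A^+$, and so $b$ has length zero.
\end{proof}

\section{Constructing the orderings}\label{sec:order}

We use three standard facts. Residually torsion-free nilpotent groups are bi-orderable. An extension of one left-orderable group by another is left-orderable. A group is left-orderable if all of its finitely generated subgroups are.

\subsection{Pure Artin groups}\label{ssec:pure}

The map \eqref{eqn:points} preserves constant sequences. So $A$ acts on $\C[N]$, with $\T_i$ replaced by pullback $\tau_i$ along
\[
u'x_i(a)\longmapsto x_i(a)\,\sigma_i(u')\qquad(u'\in N_i).
\]
The multiplication map $\delta\colon\cO\to\C[N]$ is equivariant. Write $\fm\subset\C[N]$ for the ideal of functions vanishing at the identity. It is preserved by every $\tau_i$.

\begin{exm}
If $\Gamma$ has type $A_2$, then $\C[N]=\C[a,c,z]$, where $a=f_1$, $c=f_2$ and $z$ is a minor of degree two. Here $\tau_1(a,c,z)=(a,\,z,\,az-c)$. On $\fm/\fm^2$, the square $\tau_1^2$ fixes $a$ and changes the signs of $c$ and $z$.
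\end{exm}

For $k\geq1$, let $\mathcal G_k$ be the group of algebra automorphisms of $\C[N]$ which preserve $\fm$ and act trivially on $\fm/\fm^{k+1}$. The next lemma is the usual argument of Andreadakis \cite{And}.

\begin{lem}\label{lem:unipotent}
The group $\mathcal G_1$ is residually torsion-free nilpotent.
\end{lem}
\begin{proof}
If $\phi\in\mathcal G_k$, then $\phi-1$ maps $\fm^l$ into $\fm^{l+k}$. Hence $[\mathcal G_k,\mathcal G_l]\subseteq\mathcal G_{k+l}$. Moreover, $\phi\mapsto\phi-1$ embeds $\mathcal G_k/\mathcal G_{k+1}$ in the complex vector space $\Hom(\fm/\fm^2,\fm^{k+1}/\fm^{k+2})$. So each $\mathcal G_1/\mathcal G_k$ is torsion-free nilpotent. Since $\bigcap_k\fm^k=0$, we have $\bigcap_k\mathcal G_k=1$.
\end{proof}

\begin{lem}\label{lem:signs}
There is a homomorphism $\chi\colon P\to X$ such that $b\mapsto\chi(b)\tau_b$ is a homomorphism $P\to\mathcal G_1$.
\end{lem}
\begin{proof}
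A function of weight $\gamma$ is a sum of terms $f_i^k\psi$, where $\psi$ is left-invariant under $x_i(\C)$ and has weight $\gamma-k\alpha_i$. The map $\tau_i$ sends such a term to one of weight $s_i\gamma+2k\alpha_i$. So $\tau_i$ normalises $X$, and acts on it by $s_i$. In particular $\tau_b$ commutes with $X$ for all $b\in P$.

By Lemma~\ref{lem:classical}, $\tau_i^2$ acts on $\fm/\fm^2$ as $\chi_i$ does. The group $P$ is normally generated by the squares $s^2$. Hence, for each $b\in P$, the map $\tau_b$ acts on $\fm/\fm^2$ as some $\chi(b)\in X$. This element is unique because $X$ acts faithfully on $\fm/\fm^2$, so $\chi$ is a homomorphism. Since $\chi(b)^2=1$ and $X$ commutes with $\tau_P$, the result follows.
\end{proof}

\begin{thm}\label{thm:pure}
The group $P$ is residually torsion-free nilpotent, and hence bi-orderable.
\end{thm}
\begin{proof}
Let $\mathfrak M\subset\cO$ be the ideal of the constant sequence $(1)_m$. Then $\mathfrak M/\mathfrak M^2$ is a direct sum of duals of root spaces, indexed by pairs $(\gamma,m)$ with $\gamma$ a positive root of $\fn$ and $m\in\Z$. By \eqref{eqn:points}, $\T_j$ sends the summand $(\alpha_j,m)$ to $(\alpha_j,m+1)$. It sends every other summand $(\gamma,m)$ to $(s_j\gamma,m)$. So each $b\in P$ sends $(\alpha_i,m)$ to $(\alpha_i,m+k_i(b))$, where the \emph{linking number} $k_i\colon P\to\Z$ is a homomorphism.

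By Lemma~\ref{lem:unipotent}, it suffices to prove that the homomorphism
\[
P\to\mathcal G_1\times\Z^I,\qquad b\mapsto\bigl(\chi(b)\tau_b,\,(k_i(b))_{i\in I}\bigr)
\]
is injective. Let $b$ lie in its kernel, and fix $i\in I$. Then $\tau_b\in X$, so $\tau_bf_i=\pm f_i$.

By Theorem~\ref{thm:kkop}(3) we have $\T_bf_{i,0}=G(\bc)$, where $\bc=\T_b\bc^i$. The function $\delta M(\bc)=\prod_m\varphi_{c_m}$ is homogeneous of degree $|\bc|$, and it is nonzero because $\C[N]$ is a domain. By Theorem~\ref{thm:kkop}(2), it is the top-degree part of $\delta G(\bc)$. But $\delta G(\bc)=\tau_bf_i$ has degree one. Hence $|\bc|=1$, and $G(\bc)=f_{j,m}$ for some $j$ and $m$.

Passing to $\mathfrak M/\mathfrak M^2$ gives $j=i$ and $m=k_i(b)=0$. So $b$ fixes $\bc^i$ for every $i$, and $b=1$ by Theorem~\ref{thm:positive}.
\end{proof}

\subsection{Preparation}\label{ssec:prep}

The quotient $A/P=W$ has torsion, so Theorem~\ref{thm:pure} does not by itself order $A$. We find a left-orderable quotient between $A$ and $W$. This uses two specialisations of a generalised Burau representation.

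\begin{ppn}\label{ppn:quotient}
There is a normal subgroup $K$ of $A$, contained in $P$, such that $A/K$ is left-orderable.
\end{ppn}
\begin{proof}
Take an oriented annulus with oriented core $\gamma_i$ for each $i\in I$. Plumb two annuli together once for each edge of $\Gamma$, preserving orientations, as in \cite{CP}. This gives a compact oriented surface $\Theta$, each component of which has boundary. It retracts onto the union of the cores, so their classes are linearly independent in $H_1(\Theta,\Z)$. The intersection numbers $\epsilon_{ij}=-\epsilon_{ji}$ are $\pm1$ on edges of $\Gamma$, and zero otherwise.

The Dehn twists about the cores define a homomorphism $\phi$ from $A_\Gamma$ to the mapping class group of $\Theta$ relative to its boundary. The target is left-orderable \cite{RW}. With a suitable sign convention, the $i$th twist sends $[\gamma_j]$ to $[\gamma_j]+\epsilon_{ij}[\gamma_i]$.

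Next, let $(v_i)_{i\in I}$ be a basis of a free $\Z[z^{\pm1}]$-module, and define operators $E_i$ by
\[
E_iv_j=
\begin{cases}
-(1+z)v_i&\text{if }j=i,\\
v_i&\text{if }\epsilon_{ij}=1,\\
zv_i&\text{if }\epsilon_{ij}=-1,\\
0&\text{otherwise.}
\end{cases}
\]
Then $E_i^2=-(1+z)E_i$. We have $E_iE_jE_i=zE_i$ for adjacent vertices, and $E_iE_j=0$ for distinct non-adjacent ones. For adjacent vertices it follows that
\[
(1+E_i)(1+E_j)(1+E_i)=1+E_i+E_j+E_iE_j+E_jE_i,
\]
which is symmetric in $i$ and $j$. The operators $1+E_i$ have determinant $-z$, so they define a representation $\beta$ of $A_\Gamma$. At $z=1$ it is the reflection representation on $Q$. At $z=-1$ it is the above action on the span of the $[\gamma_j]$.

Let $K$ be the kernel of $(\phi,\beta)$ on $A$. An element of $K$ acts trivially on $Q$, and hence on $V$ by \eqref{eqn:pi}. So $K\subseteq P$.

The kernel of $A/K\to\phi(A)$ embeds, through $\beta$, in the group of invertible matrices congruent to the identity modulo $z+1$. Filter this group by powers of $z+1$. We obtain a central series with trivial intersection, whose quotients embed in the additive group of integer matrices. So this kernel is residually torsion-free nilpotent, and $A/K$ is an extension of left-orderable groups.
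\end{proof}

\subsection{Main result}\label{ssec:main}

\begin{thm}\label{thm:left}
Let $(W,S)$ be any Coxeter system, with $S$ possibly infinite. Then its Artin group $A$ is left-orderable.
\end{thm}
\begin{proof}
Suppose that $S$ is finite, and take $K$ as in Proposition~\ref{ppn:quotient}. Then $A/K$ is left-orderable, and $K\subseteq P$ is left-orderable by Theorem~\ref{thm:pure}. Hence so is $A$.

In general, a finitely generated subgroup of $A$ lies in $A_J$ for some finite $J\subseteq S$. By \cite{vdL}, $A_J$ is the Artin group of $(W_J,J)$, so the finite case applies.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:left} cannot be strengthened to bi-orderability. If $3\leq m=m_{st}<\infty$, then $(st)^m=(ts)^m$ and $st\neq ts$ in $A$, whereas roots are unique in a bi-orderable group.
\end{rmk}

\begin{cor}\label{cor:rings}
For every Artin group $A$ and every field $k$, the ring $k[A]$ has no zero divisors and only trivial units. If $S$ is finite, then $A$ has a locally indicable subgroup of finite index.
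\end{cor}
\begin{proof}
The first statement holds for all left-orderable groups; see \cite{DDRW}. For the second, $W$ has a subgroup $W_0$ of finite index which embeds in a right-angled Artin group \cite{HW}. Then $W_0$ is bi-orderable by \cite{DT}, and $P$ is bi-orderable by Theorem~\ref{thm:pure}. Bi-orderable groups are locally indicable, and local indicability is preserved by extensions. So the preimage of $W_0$ in $A$ is locally indicable.
\end{proof}

\end{document}
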